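\documentclass[a4paper,reqno]{amsart}
\usepackage{amssymb,amsmath}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\s}{\mathbb{S}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\w}{\omega}
\newcommand{\e}{\varepsilon}
\newcommand{\bd}{\partial}
\newcommand{\OB}{\operatorname{OB}}
\newcommand{\var}{\operatorname{var}}
\newcommand{\coker}{\operatorname{coker}}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}

\begin{document}

\title{Strong symplectic foliations on prescribed five-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A codimension-one foliation is strong symplectic if some closed two-form is symplectic on its leaves. We use symplectic fillings of cosymplectic manifolds to construct such foliations on manifolds given in advance. On a closed, simply connected five-manifold with $b_2>0$ they exist in every homotopy class of almost contact structures. An arbitrary closed almost contact five-manifold carries one after a single connected sum with $\s^2\times\s^3$.
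\end{abstract}

\maketitle

\section{Introduction and statement of main results}

A Poisson structure of corank one on $M^{2n+1}$ amounts to a codimension-one foliation $\F$ together with a smoothly varying symplectic form on its leaves. When $\F$ is cooriented, the underlying homotopical datum is an {\bf almost contact structure}: a cooriented hyperplane field endowed with a nondegenerate two-form.

The leafwise form need not extend to a closed form on $M$. Asking that it does singles out a much narrower class of structures:

\begin{definition}
A {\bf strong symplectic foliation} on $M$ is a pair $(\F,\w)$, where $\F$ is a smooth, cooriented foliation of codimension one, and $\w\in\Omega^2(M)$ is closed and nondegenerate on the leaves of $\F$.
\end{definition}

These are also called \emph{$2$-calibrated} foliations. In dimension three they are the taut foliations, which by Novikov's theorem \cite{No} severely restrict a closed ambient manifold: it must be prime, with infinite fundamental group. Mart\'inez Torres \cite{Ma} proposed strong symplectic foliations as their higher-dimensional counterpart, and they do retain some rigidity. They obey a Lefschetz hyperplane theorem \cite{MPP}, and Gironella, Niederkr\"uger and Toussaint \cite{GNT} showed that they have no non-trivial Lagrangian vanishing cycles. This leads to two existence problems, which we study in dimension five:

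\begin{enumerate}
\item[(P1)] Which almost contact structures on a given closed manifold are homotopic to a strong symplectic foliation?
\item[(P2)] Which closed manifolds occur as connected summands of manifolds with a strong symplectic foliation?
\end{enumerate}

Earlier existence results on prescribed manifolds mostly do not require $\w$ to be closed. Mitsumatsu \cite{Mi} found a symplectic foliation on $\s^5$, and Gironella and Toussaint \cite{GT} found symplectic foliations on many simply connected five-manifolds. These constructions use separating compact leaves, which Stokes' theorem forbids when $\w$ is closed. In the strong setting, the closest earlier work is that of Venugopalan \cite{Ve}, who built a five-dimensional example with a contractible closed transversal, and conjectured that no closed example is simply connected.

We answer (P1) completely for simply connected five-manifolds and non-exact forms:

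\begin{theoremA}
An almost contact structure on a closed, simply connected five-manifold $M$ is homotopic to a strong symplectic foliation $(\F,\w)$ with $[\w]\neq0$ if and only if $b_2(M)>0$.
\end{theoremA}

For example, every almost contact structure on either $\s^3$-bundle over $\s^2$ is homotopic to a strong symplectic foliation. This is incompatible with the conjecture just mentioned, but the content of Theorem A is that both the manifold and the homotopy class are given in advance.

A connected summand of a closed almost contact five-manifold is itself almost contact, since this is equivalent to the vanishing of $W_3$. There is no other condition in (P2), and the same complementary summand always works:

\begin{theoremB}
Let $M$ be any closed, connected five-manifold with an almost contact structure $\xi$. Then $M\#(\s^2\times\s^3)$ carries a strong symplectic foliation. In fact, among the infinitely many homotopy classes of almost contact structures which agree with $\xi$ on $M$ minus a ball, all but finitely many contain one.
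\end{theoremB}

Both statements follow from a result valid in all odd dimensions from five on. We write $\OB(V,\varphi)$ for the open book with page $V$ and monodromy $\varphi$.

\begin{theoremC}
Let $V^{2n}$, $n\geqslant2$, be a symplectic filling of a symplectic mapping torus with fibre $F$, and let $\varphi$ be a symplectomorphism supported in the interior of $V$. Suppose that some class in $H^1(\bd V;\Z)$ takes the value $1$ on a loop $c$ in $F$ which is contractible in $V$. Then $\OB(V,\varphi)$ carries a strong symplectic foliation with $[\w]\neq0$. If $n=2$, its spin$^c$ structure restricts on a page to that of the symplectic form of $V$.
\end{theoremC}

The starting point is an idea of Frejlich, Mart\'inez Torres and Miranda \cite{FMM}, who construct closed $b$-symplectic manifolds by gluing symplectic manifolds along cosymplectic boundaries, and obtain the pieces from Dehn twists and from Eliashberg's work \cite{El}. We apply this to a circle of such pieces. The mapping torus of $\varphi$ is foliated by copies of $V$, and it has to be closed up by an $F$-bundle over a solid torus. Pulling back a foliation of the solid torus would bring in a Reeb component. We replace that component by a block made from two exteriors of a slice knot, attached with a twist which depends on the point of $F$. Because of the twist, the loop $c$ kills the knot groups, and the $s$-cobordism theorem then shows that the manifold has not changed.

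Several other ingredients are borrowed. Gluing foliations along transverse submanifolds and modifying them by Dehn twists come from \cite{IM,Ma}, and placing vanishing cycles over closed transversals comes from \cite{Ve}. We use Fintushel--Stern knot surgery \cite{FS}, and a variant of Gompf's device of killing a loop by tilting a symplectic submanifold along it \cite{Go}. The circle action in Lemma \ref{lem:knot} is in the spirit of \cite{GS}. Realizing simply connected five-manifolds by open books built from singularities follows van Koert \cite{vK}.

\begin{remark}
Our foliations always contain closed symplectic submanifolds in their leaves, so $\w$ is never exact. We therefore do not decide (P1) for rational homology spheres such as $\s^5$, nor whether the summand in Theorem B can always be omitted.
\end{remark}

\section{Cosymplectic boundaries and foliated three-manifolds}

This section fixes conventions and prepares the three-dimensional pieces of the construction. We identify $\s^1$ with $\R/\Z$.

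\subsection{Almost contact five-manifolds}\label{sub:ac}

Since $SO(5)/U(2)=\CP^3$, homotopy classes of almost contact structures on an oriented five-manifold correspond bijectively to spin$^c$ structures. They exist exactly when $W_3=0$, and then form a torsor over $H^2(M;\Z)$.

We use the following classification \cite{Ba,Ge,Ha}. If $(M,\xi)$ is a closed, simply connected almost contact five-manifold, then
\begin{equation}\label{eq:H2}
H_2(M;\Z)\cong\Z^{b}\oplus\bigoplus_{i=1}^q(\Z/k_i)^2,\qquad k_i\geqslant 2.
\end{equation}
Up to diffeomorphism and homotopy, $(M,\xi)$ is determined by this group and by the divisibility of $c_1(\xi)$, which is taken to be zero when $c_1(\xi)=0$.

\subsection{Fillings and open books}

A {\bf symplectic filling of a symplectic mapping torus} is a compact, connected symplectic manifold $(V,\w_V)$ with a fibration $\theta:\bd V\to\s^1$, such that $\eta:=\w_V|_{\bd V}$ is symplectic on the fibres. We assume that $F:=\theta^{-1}(0)$ is connected, and put $\w_F:=\eta|_F$. The pair $(d\theta,\eta)$ is a cosymplectic structure. After replacing $\theta$ by $-\theta$ if necessary, $\bd V$ has a collar $(-\delta,0]\times\bd V$ on which
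\begin{equation}\label{eq:collar}
\w_V=\eta+dx\wedge d\theta;
\end{equation}
see \cite[Section 2]{FMM}.

Let $\varphi$ be a symplectomorphism supported in the interior of $V$. The fibres of the mapping torus $\tau:V_\varphi\to\s^1$ and the closed form induced by $\w_V$ define a strong symplectic foliation on $V_\varphi$. The {\bf open book} is
\[
\OB(V,\varphi):=V_\varphi\cup_{\bd V\times\s^1}(\bd V\times\D^2).
\]

\subsection{Closed transversals}

The next statement is a form of Thurston's trick.

\begin{lemma}\label{lem:transversal}
Let $K$ be a framed closed transversal in the interior of a three-manifold with a strong symplectic foliation $(\F,\Omega)$. After changing $\Omega$ in an arbitrarily small neighborhood of $K$, there is a tubular neighborhood $\D^2\times\s^1$ inducing the given framing, in which the leaves are the discs and $\Omega$ is a constant area form of $\D^2$.
\end{lemma}

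\begin{proof}
Small leafwise discs around the points of $K$ form a tubular neighborhood, and rotating them realizes any framing. On this solid torus $\Omega=d\lambda$. Let $\Omega_0$ be the standard area form of the disc, oriented like $\Omega$. Choose compactly supported functions $\chi,f\geqslant0$ on the open disc, with $\chi=1$ near $0$ and $f=1$ on the support of $\chi$. For large $a>0$ the closed form $\Omega-d(\chi\lambda)+af\Omega_0$ is positive on the leaves, and it equals $a\Omega_0$ near $K$.
\end{proof}

The exterior of a fibred knot is the mapping torus of an area-preserving diffeomorphism of its fibre, supported in the interior. It can therefore replace the neighborhood $\D^2\times\s^1$ above, with its fibres replacing the discs and its meridians replacing the circles $\{\ast\}\times\s^1$. The result of this {\bf knot surgery} is again a strong symplectic foliation.

\subsection{A foliated slice knot exterior}

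Let $X$ be the exterior of the square knot, the connected sum of a trefoil and its mirror image. This knot is smoothly slice. We denote its meridian and preferred longitude, suitably oriented, by $m$ and $\ell$.

\begin{lemma}\label{lem:knot}
There are a closed interval $I\subsetneq\s^1$ and a function $v(s,t)$ on $\T^2$, supported in $\s^1\times\operatorname{int}I$, with the following property. For each $j\in\Z$, $X$ has a strong symplectic foliation which, on a collar with torus coordinates $(s,t)$ and outward coordinate $r$, is given by
\begin{equation}\label{eq:torus}
\F=\ker\big(dt-v(s,t)\,ds\big),\qquad \Omega=ds\wedge dr,
\end{equation}
where the $s$-circles represent $m$ and the $t$-circles represent $\ell+jm$.
\end{lemma}

\begin{proof}
Choose a diffeomorphism $f$ of $\R$ commuting with $t\mapsto t+1$, such that $f(t)=t$ near $0$ and $f(t)=t-\frac16$ near $\frac12$. Put
\[
a(t):=f\big(f^{-1}(t)+\tfrac12\big),\qquad b(t):=t+\tfrac13,\qquad h:=b^{-1}a.
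\]
Then $a^2=b^3$ is the unit translation. The map $h$ is the identity near $\Z$, but is not the identity, since $a^2\neq b^2$.

Let $O$ be the disc with two cone points, of orders $2$ and $3$. Write its orbifold group as $\Gamma=\langle\bar a,\bar b\mid\bar a^2,\bar b^3\rangle$, with $\bar b^{-1}\bar a$ the boundary loop. The maps $a,b$ define an action of $\Gamma$ on $\s^1$ in which finite subgroups act freely. Hence $Q:=(\widetilde O\times\s^1)/\Gamma$ is a Seifert manifold, with $\pi_1(Q)=\langle a,b\mid a^2=b^3\rangle$. Its horizontal foliation and the pullback of an area form of $O$ make up a strong symplectic foliation.

The boundary foliation is the suspension of $h$. Trivialize $\bd Q$ using an isotopy from the identity to $h$ which is stationary near $\Z$. This gives coordinates as in \eqref{eq:torus}, with $v=0$ near $t=0$. The $t$-circles are Seifert fibres, and the $s$-circles represent $b^{-1}a$. Dehn filling along the $s$-circles adds a regular fibre and kills $\pi_1(Q)$, so it produces the $(2,3)$ Seifert fibration of $\s^3$. Thus $Q$ is a trefoil exterior, and the $s$-circles are meridians.

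Choose $t_0$ with $h(t_0)\neq t_0$. In the horizontally foliated strip $[0,1]\times\R$, with $(1,t)$ glued to $(0,h(t))$, the segment from $(0,h(t_0))$ to $(1,t_0)$ closes up. After smoothing, it gives a closed transversal in $\bd Q$ isotopic to the meridian. Push it into the interior, and perform knot surgery along it with the zero framing, using the mirror trefoil. Such a surgery along a meridian is the usual satellite description of a connected sum. The result is therefore $X$, and a smaller collar is unchanged.

It remains to adjust the $t$-circles, which meet $m$ once. Let $\beta:\s^1\to\s^1$ have any prescribed degree and vanish near $I$, and put $s':=s-\beta(t)$. Then $dt-v(s,t)ds=dt-v(s',t)ds'$. On the collar replace $\Omega$ by $(ds-\chi(r)\,d\beta)\wedge dr$, where $\chi$ goes from $0$ to $1$ as $r$ increases. This form is closed. It has the same restriction to the leaves as $\Omega$, because $v=0$ wherever $d\beta\neq0$. Near the boundary we recover \eqref{eq:torus} in the coordinates $(s',t,r)$, and the class of the $t$-circles has changed by $(\deg\beta)\,m$.
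\end{proof}

Let $X_0$ and $X_1$ be copies of $X$ with the structures corresponding to $j=0$ and $j=1$. Reversing the signs of $r$ and $\Omega$ on $X_1$, we obtain a closed manifold
\begin{equation}\label{eq:Y}
Y:=X_0\cup\big(\T^2\times[-1,1]\big)\cup X_1
\end{equation}
with a strong symplectic foliation $(\F_Y,\Omega_Y)$, given by \eqref{eq:torus} on the middle piece.

\section{Foliating open books}

In this section $V$, $\varphi$ and $c$ are as in Theorem C. We fix a smooth map $u:\bd V\to\s^1$ which has degree one on $c$. We first build a closed manifold $M'$ with a strong symplectic foliation out of three pieces $B$, $E$ and $V_\varphi$, and then identify it with $\OB(V,\varphi)$.

\subsection*{The block $B$}

Give $Y\times F$ the foliation by products of leaves with $F$, and the form $\Omega_Y+\w_F$. On $\T^2\times[-1,1]\times F$, with points $(s,t,r,p)$, we use in place of $s$ the coordinate
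\[
\sigma:=s-u(p).
\]
Let $\Delta_\rho$ be the open disc of radius $\rho$ about the origin in the coordinates $(\sigma,r)$, fix $\e=\frac18$, and define
\[
B:=(Y\times F)\smallsetminus\{(\sigma,r)\in\Delta_\e\}.
\]
With $A:=\overline\Delta_{2\e}\smallsetminus\Delta_\e$, the boundary of $B$ has the collar $A\times\s^1\times F$. There the foliation and the two-form are
\begin{equation}\label{eq:overlap}
\ker\big(dt-v(u+\sigma,t)\,d(u+\sigma)\big),\qquad \w_F+d\sigma\wedge dr+du\wedge dr.
\end{equation}

\subsection*{The bundle $E$}

Form a punctured torus $\Sigma$ by adding a handle to $\overline\Delta_{2\e}$ inside $\Delta_{\e/2}$. Give it an area form equal to $d\sigma\wedge dr$ on $A':=\overline\Delta_{2\e}\smallsetminus\Delta_{\e/2}$. Let $t:N\to\s^1$ be the mapping torus of an area-preserving representative of the trefoil monodromy, supported away from $A'$, and let $\Omega_N$ be the induced closed two-form. Thus $N\subset\s^3$ is a trefoil exterior, whose meridians are the $t$-circles in $A'\times\s^1$. Choose a closed interval $J\subset\s^1$ disjoint from $I$, and trivialize $(N,\Omega_N)$ over $I$ and over $J$.

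The fibre $\Sigma$ is a plumbing of two Hopf bands. Let $y\subset\Sigma\smallsetminus A'$ be the core of one of them. As $y$ is non-separating, there is a closed one-form $\kappa$ supported in $\Sigma\smallsetminus A'$ and positive along $y$. Choose a function $\psi(t)$ supported in the interior of $J$, with $\psi(t_1)\neq0$ for some $t_1$. Then
\[
\F_N:=\ker\big(dt-\psi(t)\kappa\big)
\]
is a foliation, $\Omega_N$ is positive on its leaves, and $K:=y\times\{t_1\}$ is a closed transversal. In $\s^3$, the knot $K$ is trivial and has linking number zero with the trefoil. Apply Lemma \ref{lem:transversal} to $K$, with the Seifert framing and inside $(\Sigma\smallsetminus A')\times J$, and keep the name $\Omega_N$ for the new form. Let $N^\circ$ be the complement in $N$ of a smaller open round tube about $K$.

There is a smooth map $g:N^\circ\to\s^1$, representing the linking number with $K$, such that:
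\begin{itemize}
\item $g$ is the polar angle of $\D^2$ near the boundary of the tube;
\item $g=0$ on $A'\times\s^1$;
\item $g$ is independent of $t$ on $\Sigma\times I$.
\end{itemize}
Indeed, the first condition is compatible with the linking class by our choice of framing. The linking class vanishes on $A'\times\s^1$, so on $(\Sigma\times I)\cup(A'\times\s^1)$ it is represented by a map $\Sigma\to\s^1$ which is zero on $A'$. The homotopy extension property now gives $g$.

Consider the $F$-bundle
\[
E:=g^*\bd V=\{(q,p)\in N^\circ\times\bd V\mid g(q)=\theta(p)\}.
\]
We pull back functions and forms from both factors without change of notation. Over $A'\times\s^1$ we have $E=A'\times\s^1\times F$. Let $\chi$ be a function on $\Sigma$, supported in $A'$ and equal to $1$ on $A$, and put
\[
w:=u+\chi\sigma,\qquad
\alpha_E:=dt-\psi(t)\kappa-v(w,t)\,dw,\qquad
\w_E:=\eta+\Omega_N+du\wedge d(\chi r).
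\]

\begin{lemma}\label{lem:glue}
The pair $(\ker\alpha_E,\w_E)$ is a strong symplectic foliation on $E$. It glues to those of $B$ and $V_\varphi$, giving a strong symplectic foliation with non-exact form on a closed manifold $M':=B\cup E\cup V_\varphi$.
\end{lemma}

\begin{proof}
The form $\w_E$ is closed, and we claim that
\begin{equation}\label{eq:top}
\w_E^n=n\,\eta^{n-1}\wedge\Omega_N.
\end{equation}
For dimension reasons $\eta^n=0$ and $\Omega_N^2=0$. The term $du\wedge d(\chi r)$ is supported over $A'\times\s^1$, where $\eta=\w_F$, $\Omega_N=d\sigma\wedge dr$, and $du$ is a form on $F$. Its products with itself, with $\Omega_N$ and with $\w_F^{n-1}$ all vanish, which proves \eqref{eq:top}.

Where $t\notin I$, the distribution $\ker\alpha_E$ is the pullback of $\F_N$. By \eqref{eq:top}, $\w_E$ is nondegenerate on it.

The part of $E$ over $\Sigma\times I$ is a product $E_0\times I$, on which $w$ and $\w_E$ are pulled back from $E_0$. By \eqref{eq:top}, $\w_E$ is symplectic on $E_0$. Here $\psi=0$ and $\alpha_E(\bd_t)=1$, so $\ker\alpha_E$ projects isomorphically onto $TE_0$, and is symplectic. It is integrable because $\alpha_E$ is the pullback of a one-form on $\T^2$ under $(w,t)$.

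On $A\times\s^1\times F$ the structure is exactly \eqref{eq:overlap}, so we may glue $E$ to $B$ by identifying these two collars. Near the other boundary component, let $\rho\geqslant\rho_0$ be the radius in $\D^2$ and $\tau$ the coordinate along $K$. There $E$ is the product of $\bd V$ with the $(\rho,\tau)$-annulus, the foliation is $\ker d\tau$, and $\w_E=\eta+dx\wedge d\theta$, where $x$ is a positive multiple of $\rho^2-\rho_0^2$. By \eqref{eq:collar}, this continues the structure of $V_\varphi$.

Finally, a copy of $F$ in $\bd V_\varphi$ is a closed symplectic submanifold of positive dimension. Hence the resulting two-form is not exact.
\end{proof}

\subsection*{The diffeomorphism type}

Let $M^\circ$ be the complement in $M'$ of the interiors of $X_0\times F$ and $X_1\times F$. Let $U$ be the exterior of the unknot, and let $C$ be the exterior in $\s^3\times[0,1]$ of a smooth concordance from the square knot to the unknot. Then
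\[
\bd C=X\cup\big(\T^2\times[0,1]\big)\cup U,\qquad H_*(C,X;\Z)=H_*(C,U;\Z)=0,
\]
and the middle part of $\bd C$ matches meridians and preferred longitudes. For $Z$ equal to $X$, $U$ or $C$, the group $\pi_1(Z)$ is normally generated by $m$, and $\ell$ is null-homologous in $Z$. Attaching two copies $Z_0,Z_1$ along the tori $\bd X_0,\bd X_1$, we form the space
\[
M(Z):=M^\circ\cup(Z_0\times F)\cup(Z_1\times F).
\]
In particular $M(X)=M'$.

\begin{lemma}\label{lem:unknot}
$M(U)$ is diffeomorphic to $\OB(V,\varphi)$, by a diffeomorphism which is the identity on $V_\varphi$.
\end{lemma}

\begin{proof}
Replace $X_i$ by the solid torus $U_i$ in \eqref{eq:Y}. The $t$-circles bound discs in $U_0$, and the difference of a $t$-circle and an $s$-circle bounds a disc in $U_1$. We thus obtain a genus one Heegaard splitting of $\s^3$, and translation in $s$ extends to a circle action on this sphere. The circle $\{s=r=0\}$ is an unknot, and the nearby $t$-circles are its preferred longitudes. So the complement $R$ of the tube $\{(s,r)\in\Delta_\e\}$ is a solid torus in which the $t$-circles bound discs.

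The map $(q,p)\mapsto(u(p)\cdot q,p)$ carries $R\times F$ onto the piece of $M(U)$ which replaces $B$, and takes the coordinate $s$ to $\sigma$. Now $N\cup R=\s^3$, and $g$ extends by zero over $R$. It follows that the complement of the interior of $V_\varphi$ in $M(U)$ is the bundle $g^*\bd V$ over the exterior of $K$ in $\s^3$.

Since $K$ is a Seifert-framed unknot, this exterior is $\s^1\times\D^2$, with $\tau$ the angle on $\bd\D^2$, and $g$ agrees on the boundary with the first projection. The two maps are homotopic relative to the boundary, because $H^1(\s^1\times\D^2,\bd;\Z)=0$. Hence $g^*\bd V\cong\bd V\times\D^2$ relative to the boundary.
\end{proof}

The loop $c$ and the twist by $u$ enter only in the next statement. Fix a point $p$ on $c$.

\begin{lemma}\label{lem:pi1}
For $Z=X,U,C$, the inclusion of $M^\circ$ identifies $\pi_1(M(Z))$ with the quotient of $\pi_1(M^\circ)$ by the normal closure of the groups $\pi_1(\bd X_i\times\{p\})$, $i=0,1$.
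\end{lemma}

\begin{proof}
By van Kampen's theorem, that quotient is what one obtains from $\pi_1(M(Z))$ by killing the groups $\pi_1(Z_i\times\{p\})$. So it suffices to show that their images $G_i$ are already trivial. Write $m_i,\ell_i\in G_i$ for the meridian and longitude.

First, the copy of $c$ in any fibre of $E$ is contractible in $M^\circ$. To see this, move it through the fibres along a path in $N^\circ$ which ends on the boundary of the tube about $K$. Projecting this homotopy to $\bd V$ shows that the final loop, which lies in the boundary of a page, is freely homotopic there to $c$. It therefore contracts in that page.

Take the copy of $c$ at $\sigma=0$, $r=\mp\e$, and slide it to $r=\mp1$, keeping $\sigma$ and $t$ fixed. Along this loop $s=u$, so it represents $(m,c)\in\pi_1(Z_i)\times\pi_1(F)$. Thus $m_i$ is the image of an element of $\pi_1(F)$, and is central in $G_i$. As $m_i$ normally generates $G_i$, the group $G_i$ is cyclic with generator $m_i$. In particular $\ell_i=1$.

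The $t$-circles in $B\cap(\T^2\times[-1,1]\times F)$ are all freely homotopic. They represent $\ell_0$ at one end and $\ell_1m_1$ at the other. Hence they are contractible, and $m_1=1$.

Since $F$ is connected, $\theta$ has a section through $p$. Its pullback is a section $N^\circ\to E$ which is constant, equal to $p$, over $A\times\s^1$. The induced map $\pi_1(N^\circ)\to\pi_1(M(Z))$ kills the $t$-circles, so it factors through $\pi_1(\s^3\smallsetminus K)=\Z$. As $\bd\Sigma$ does not link $K$, the circle $\bd\Delta_\e\times\{t\}\times\{p\}$ is contractible. This circle, $m_0$ and $m_1$ bound a pair of pants in $B$, on which $t$ and $p$ are constant. Therefore $m_0=1$.
\end{proof}

\begin{proof}[Proof of Theorem C]
The manifold
\[
\mathcal W:=\big(M^\circ\times[0,1]\big)\cup(C_0\times F)\cup(C_1\times F)
\]
is a cobordism from $M'$ to $M(U)$, homotopy equivalent to $M(C)$. By Lemma \ref{lem:pi1}, both ends have the same fundamental group $\pi$ as $\mathcal W$, and $\pi_1(C_i)$ maps trivially to $\pi$. By excision, the cellular complex of $(\mathcal W,M')$ over $\Z[\pi]$ is therefore simple homotopy equivalent to
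\[
\bigoplus_{i=0,1}C_*(C_i,X_i;\Z)\otimes_\Z C_*(F;\Z[\pi]).
\]
Each first factor is a finite, based, acyclic complex over $\Z$, and the Whitehead group of the trivial group vanishes. So this complex is acyclic, with zero torsion. The same argument applies to the other end. Since $\dim\mathcal W\geqslant6$, the $s$-cobordism theorem \cite{Mil} shows that $\mathcal W$ is a product. By Lemmas \ref{lem:glue} and \ref{lem:unknot}, $\OB(V,\varphi)\cong M'$ carries the required foliation.

When $n=2$, the spin$^c$ structure of $M'$ extends uniquely over $\mathcal W$, and its restriction to $M(U)$ is that of the transported foliation. As $\mathcal W$ contains $V\times[0,1]$, and $V\times\{0\}$ lies in a leaf with its original symplectic form, the last assertion follows.
\end{proof}

\section{Prescribing the underlying five-manifold}

It remains to present the manifolds of Theorems A and B as open books to which Theorem C applies.

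\subsection*{From contact to cosymplectic boundaries}

We need three known results.
\begin{itemize}
\item Every almost contact structure on a closed five-manifold is homotopic to a contact structure \cite{CPP}.
\item Every closed contact manifold is supported by an open book whose page is a Weinstein domain, and whose monodromy is a symplectomorphism supported in the interior \cite{Gi}; see also \cite{BHH}. In dimension three the binding may be taken connected, and positive stabilization preserves the contact structure.
\item Let $W$ be a four-dimensional Weinstein domain, and attach a two-handle along the connected binding of a supporting open book of $\bd W$, with the page framing. Then the symplectic form extends over the handle so as to be positive on the capped pages, which fibre the new boundary \cite[Theorem 1.1]{El}.
\end{itemize}

We also need to control the homotopy class of the binding; compare \cite{Har}.

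\begin{lemma}\label{lem:binding}
Let $W$ be a connected four-dimensional Weinstein domain. For every large $g$, $\bd W$ has a supporting open book whose page $P$ has genus $g$ and connected boundary, and such that the inclusion of $P$ extends to a null-homologous map $P\cup\D^2\to\bd W$.
\end{lemma}

\begin{proof}
Start from a page $P_0$ with connected boundary. A positive stabilization along an embedded arc adds a band to the page, and this band can be homotoped in $\bd W$ onto the arc. So every iterated stabilization $P$ comes with a map $\varrho:P\to P_0$ which is homotopic in $\bd W$ to the inclusion.

Stabilize along two embedded arcs, which may cross each other, whose endpoints alternate in a short interval of $\bd P$. The boundary stays connected and the genus increases by one. With suitable orientations, $\varrho(\bd P)\in\pi_1(P_0)$ is multiplied by the commutator of the classes of the two arcs.

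Do this once with two null-homotopic arcs, to create a handle on which $\varrho$ is trivial. From then on, every element of $\pi_1(P_0)$ is the class of an embedded arc: take an arc running once over this handle, and drag one foot of the handle along the given loop. As $\bd P_0$ is a product of commutators, finitely many further steps make $\varrho(\bd P)$ trivial. Steps with null-homotopic arcs then raise the genus at will. Now $\varrho$ extends to $P\cup\D^2\to P_0$, and $H_2(P_0)=0$.
\end{proof}

\begin{proof}[Proof of Theorem B]
Write $M=\OB(W,\varphi)$, with $W$ Weinstein, so that the spin$^c$ structure of $\xi$ restricts to that of $W$. The Milnor open book of $x^3+y^2+z^6$ on $\s^5$ has a simply connected Weinstein page, whose boundary has first homology $\Z^2$ (see the proof of Lemma \ref{lem:torsion}). Taking the boundary connected sum with this open book does not change $(M,\xi)$. So we may assume that a class $u\in H^1(\bd W;\Z)$ takes the value $1$ on a loop $c$ which is contractible in $W$.

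Choose $P$ as in Lemma \ref{lem:binding}, and let $V$ be the result of attaching Eliashberg's handle along $\gamma:=\bd P$. It is a symplectic filling of a symplectic mapping torus with fibre $F=P\cup\D^2$. Since $\pi_1(P)\to\pi_1(\bd W)$ is onto, we may take $c$ in $P$. The restriction of $u$ to $\bd W\smallsetminus\gamma$ vanishes on the boundary of a page, and so extends over $\bd V$. Hence Theorem C applies to $\OB(V,\varphi)$.

Let $\mathcal H$ denote the handle. Passing from $\OB(W,\varphi)$ to $\OB(V,\varphi)$ removes from $\bd W\times\D^2$ the product of the attaching region with $\D^2$, and glues in the rest of $\bd(\mathcal H\times\D^2)$. This is a surgery on $M$ along $\gamma$. The null-homotopy of $\gamma$ given by Lemma \ref{lem:binding} can be made an embedded disc in $M$. Thus $\OB(V,\varphi)$ is the connected sum of $M$ with an $\s^3$-bundle over $\s^2$. The second homology of that bundle is generated by the union $S$ of this disc and the core of $\mathcal H$. By Lemma \ref{lem:binding}, $S$ is homologous to $F$, which is a symplectic surface of square zero in $V$. So the foliation satisfies
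\[
c_1(S)=2-2g.
\]
This is even, and therefore the bundle is $\s^2\times\s^3$.

The map $H^2(M;\Z)\to H^2(W;\Z)$ is injective, because $M$ is obtained from $W\times[0,1]$ by attaching handles of index at least three. A two-dimensional spine of $W$ can be taken disjoint from the disc above. So, by the last assertion of Theorem C, the foliation is homotopic to $\xi$ on $M$ minus a ball.

The extensions of this homotopy class to $M\#(\s^2\times\s^3)$ are classified by $c_1(S)\in2\Z$, and we have realized all sufficiently negative values. The product of reflections of $\s^2$ and $\s^3$ is isotopic to a diffeomorphism which fixes a ball, and it reverses $S$. This gives all sufficiently positive values.
\end{proof}

\subsection*{Dehn twists}

Let $V$ be a simply connected symplectic four-manifold with connected boundary, and put $H:=H_2(V;\Z)$, so that $H_2(V,\bd V;\Z)=H^*$. Let $j:H\to H^*$ be the intersection form. A diffeomorphism $\varphi$ supported in the interior has a {\bf variation} $\var\varphi:H^*\to H$, induced by $\varphi-\operatorname{id}$ on relative cycles. We recall the following facts \cite{AGV,vK}. The manifold $\OB(V,\varphi)$ is simply connected, and the inclusion of a page induces
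\begin{equation}\label{eq:coker}
H_2(\OB(V,\varphi);\Z)\cong\coker(\var\varphi).
\end{equation}
Variations compose according to
\begin{equation}\label{eq:var}
\var(\varphi\varphi')=\var\varphi+\var\varphi'+\var\varphi\circ j\circ\var\varphi'.
\end{equation}
The Dehn twist about a Lagrangian sphere $S$ is a symplectomorphism with variation $\zeta\mapsto\pm\zeta(S)S$. Suppose that some Lagrangian spheres form a basis of a direct summand $L\subset H$. By \eqref{eq:var}, the variation of any word in their Dehn twists factors through a map $L^*\to L$. If each twist occurs exactly once, this map is triangular with diagonal entries $\pm1$, and so is an isomorphism.

We call $L$ a {\bf block} if it is the Milnor lattice of the singularity $x^3+y^2+z^6$, with a distinguished basis of vanishing cycles represented by Lagrangian spheres.

\begin{lemma}\label{lem:torsion}
If $L$ is a block and $k\geqslant1$, there is a product of Dehn twists, about Lagrangian spheres with classes in $L$, whose variation $L^*\to L$ has cokernel $(\Z/k)^2$.
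\end{lemma}

\begin{proof}
Distinguished bases differ by Picard--Lefschetz transformations and signs, so all of them are represented by Lagrangian spheres. Choose one which contains a distinguished basis of the adjacent singularity $x^3+y^2+z^5$. These eight classes span a unimodular sublattice $L_8$. Let $\varphi_8$ be the product of the corresponding eight twists, and let $\varphi_{10}$ be the product of all ten, in the order which gives the Milnor monodromy $h=1+\var\varphi_{10}\circ j$ of $L$.

The map $h$ has order six. Its eigenvalues are the products $-\zeta_3\zeta_6$, where $\zeta_3$ and $\zeta_6$ range over the non-trivial third and sixth roots of unity \cite{AGV}. Its characteristic polynomial is thus
\[
(\lambda-1)^2(\lambda+1)^2(\lambda^2+\lambda+1)^2(\lambda^2-\lambda+1).
\]
Since $\var\varphi_{10}$ is invertible, the radical of $L$ is $R=\ker(h-1)$, which has rank two. Hence $L=L_8\oplus R$, and $L/(h-1)L\cong L^*/j(L)\cong\Z^2$.

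The natural map $R\to L/(h-1)L$ has cokernel of order $|\det(h-1)|_{L/R}|=2^2\cdot3^2=36$. Its composite with
\[
\mathcal N:=1+h+\cdots+h^5:L/(h-1)L\to R
\]
is multiplication by $6$, which also has determinant $36$. So $\mathcal N$ is an isomorphism. Consequently $\var(\varphi_{10}^{6k})=k\,\mathcal N\circ\var\varphi_{10}$ has image $kR$, and it vanishes on $j(L)=L_8^*$.

As $j$ vanishes on $R$ within $L$, formula \eqref{eq:var} shows that $\var(\varphi_8\varphi_{10}^{6k})$ maps $L_8^*$ onto $L_8$ and $R^*$ onto $kR$.
\end{proof}

\begin{lemma}\label{lem:pages}
For all $d\geqslant3$ and $q\geqslant1$ there is a simply connected symplectic filling $V$ of $F\times\s^1$, with $F$ a surface of positive genus, such that $H_2(V;\Z)=\Z e\oplus L$, where:
\begin{enumerate}
\item $c_1(e)=3-d$, and $c_1$ vanishes on $L$;
\item $L$ has a basis of Lagrangian spheres which contains the distinguished bases of $q$ mutually orthogonal blocks.
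\end{enumerate}
\end{lemma}

\begin{proof}
Choose $\nu\geqslant6q$ prime to $d$, and a monic polynomial $P(z)$ of degree $\nu$ with $q$ roots of multiplicity six. Put
\[
f:=x^3(1+x^{d-3})+y^2(1+y^{d-3}-z^\nu y^{d-2})+P(z)(1+x^{d-1}).
\]
For each of these roots $z_i$, absorbing units into the coordinates shows that $f$ has the singularity $x^3+y^2+z^6$ at $(0,0,z_i)$. Let $f'$ be a Morse function obtained by adding a small generic linear form to $f$. Let $X_\lambda\subset\CP^2\times\CP^1$ be the closure of $\{f'=\lambda\}$, a hypersurface of bidegree $(d,\nu)$.

We use homogeneous coordinates $[x_0:x:y]$ and $[z_0:z]$. The linear form and $\lambda$ contribute terms divisible by $x_0^2z_0^2$. So all the $X_\lambda$ meet $\{z_0=0\}$ and $\{x_0=0\}$ in the same two curves
\[
F=\{x_0x^{d-1}+x_0^d=y^d\},\qquad G=\{a\,x^dz_0^\nu=z^\nu y^d\},
\]
where $a=2$ if $d=3$, and $a=1$ otherwise. The plane curve $F$ is smooth, of positive genus. The curve $G\smallsetminus F=\{a\,x^d=z^\nu\}\subset\C^2$ is homeomorphic to $\C$. At its only singular point, the equation of $X_\lambda$ has non-zero derivative in $x_0$, owing to the term $y^{d-1}$ of $f$. Hence every $X_\lambda$ is smooth along $F\cup G$.

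The $X_\lambda$ are therefore the fibres of a proper Lefschetz fibration over $\C$, whose critical points are those of $f'$. Equip it with the pullback of a K\"ahler form of $\CP^2\times\CP^1$. At a point of $F\cup G$ the $\lambda$-direction is tangent to the total space and lies in the kernel of this form. Thus symplectic parallel transport fixes $F\cup G$ pointwise. For a regular value $\lambda$, it follows that the vanishing cycles are Lagrangian spheres in $U_\lambda:=X_\lambda\smallsetminus(F\cup G)$. It also follows that $\C^3$ has the homotopy type of $U_\lambda$ with a three-cell attached along each vanishing cycle of a distinguished system.

So $U_\lambda$ is simply connected, and these spheres form a basis of $L:=H_2(U_\lambda)$. Take $\lambda$ small, and the linear form much smaller. Join $\lambda$ to the critical values near $0$ by paths in a small disc. The Milnor fibres of the points $(0,0,z_i)$ are disjoint in $U_\lambda$, and this gives (2).

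Let $V$ be the complement in $X_\lambda$ of a symplectic tubular neighborhood $F\times\D^2$ which misses the spheres. It is homotopy equivalent to $X_\lambda\smallsetminus F$, and so is simply connected. By duality, $H_i(X_\lambda\smallsetminus F,U_\lambda)\cong H_c^{4-i}(\C)$. This gives an exact sequence
\[
0\longrightarrow L\longrightarrow H_2(V;\Z)\longrightarrow\Z\longrightarrow0,
\]
whose last map is the intersection number with $G$. By adjunction, $c_1(V)$ is $3-d$ times that map. Any $e$ with $e\cdot G=1$ then satisfies (1).
\end{proof}

\begin{proof}[Proof of Theorem A]
The condition $b_2(M)>0$ is clearly necessary. Conversely, let $H_2(M;\Z)$ be as in \eqref{eq:H2} with $b\geqslant1$, and write the divisibility of $c_1(\xi)$ as $d-3$. Take $V$ from Lemma \ref{lem:pages}, with $q+b$ blocks. Split the basis of $L$ so that
\[
H_2(V;\Z)=\Z e\oplus L_1\oplus\cdots\oplus L_q\oplus L'\oplus L'',
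\]
where the $L_i$ are $q$ of the blocks, and $L''$ has rank $b-1$.

Let $\varphi_i$ be the word given by Lemma \ref{lem:torsion} for $L_i$ and $k_i$, and put $\bar\varphi:=\varphi_1\cdots\varphi_q$. The blocks are orthogonal, so $\var\bar\varphi$ is the direct sum of the $\var\varphi_i$. Let $\varphi'$ be the product of the twists about the basis of $L'$, and put $\varphi:=\bar\varphi\varphi'$. By \eqref{eq:var},
\[
\var\varphi(\zeta)=\var\bar\varphi\big(\zeta+j\var\varphi'(\zeta)\big)+\var\varphi'(\zeta).
\]
The restrictions of $\zeta$ to $L'$ and to the $L_i$ can be chosen independently. So the image of $\var\varphi$ is the sum of $L'$ and the image of $\var\bar\varphi$. By \eqref{eq:coker},
\[
H_2(\OB(V,\varphi);\Z)\cong\Z e\oplus L''\oplus\bigoplus_{i=1}^q(\Z/k_i)^2\cong H_2(M;\Z).
\]

Theorem C applies, with $c$ any non-separating simple closed curve in $F$. It gives a strong symplectic foliation with $[\w]\neq0$ on the simply connected manifold $\OB(V,\varphi)$. Its first Chern class takes the value $3-d$ on $e$ and vanishes on $L''$, so it has divisibility $d-3$. By the classification recalled in \S\ref{sub:ac}, some diffeomorphism $\OB(V,\varphi)\to M$ carries this foliation into the homotopy class of $\xi$.
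\end{proof}

\begin{remark}[Higher dimensions]
The product of a strong symplectic foliation with a symplectic manifold is again one. Hence the product of any manifold in Theorem A with $b_2>0$, or of any connected sum in Theorem B, with a closed symplectic manifold carries a strong symplectic foliation.
\end{remark}

\end{document}
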